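\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{question}[mainthm]{Question}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{setup}[lemma]{Setup}
\newtheorem{assumption}[lemma]{Assumption}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rep}{\operatorname{rep}}
\newcommand{\att}{\operatorname{att}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title[The Smooth Closing Lemma With A Circle Symmetry]{The Smooth Closing Lemma for Hamiltonian Systems with a Circle Symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
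We prove the $C^\infty$ closing lemma, in every dimension, for Hamiltonian systems with a circle symmetry. Nothing is assumed about the reduced dynamics. In particular, the lemma holds for every contact form that is invariant under a non-trivial circle action. It also holds for every autonomous Hamiltonian diffeomorphism: an arbitrarily $C^\infty$-small time-periodic forcing creates a periodic orbit through any given open set. By an example of Herman, the forcing cannot be taken independent of time.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Pugh and Robinson \cite{PR} showed that a $C^2$-small change of a proper Hamiltonian creates a periodic orbit through any given open set. The \emph{smooth closing problem} asks for the same conclusion with a $C^\infty$-small change (cf. \cite{Sm}). For autonomous perturbations, Herman showed that the answer can be negative.

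\begin{mainthm}[\cite{H91}]\label{thm:herman}
For each $n\ge2$, there are a symplectic form on $\T^{2n}$, a Hamiltonian $H$ and a non-empty open set $U$ such that no Hamiltonian $C^\infty$-close to $H$ has a periodic orbit meeting $U$.
\end{mainthm}

For Reeb flows and Hamiltonian diffeomorphisms, the problem is open. It has a positive answer in the lowest dimensions, by work of Irie \cite{I15} on contact $3$-manifolds and of Asaoka--Irie \cite{AI} on surfaces. In dimension $3$, Irie proved the \emph{strong closing property}: for every non-zero $f\ge0$, some contact form $(1+tf)\alpha$ with $t\in[0,1]$ has a closed orbit meeting the support of $f$.

In higher dimensions, Chaidez--Datta--Prasad--Tanny \cite{CDPT} established the strong closing property for ellipsoids, and for certain other Reeb flows contained in a torus action. Xue \cite{X}, Cineli--Seyfaddini \cite{CS} and Chaidez--Tanny \cite{CT} treated further systems, which are integrable or nearly periodic in various senses. At the opposite extreme, smooth closing lemmas follow from hyperbolicity \cite{K,GS}. See \cite{I26} for a survey.

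In this paper, we prove smooth closing lemmas that require neither near periodicity nor hyperbolicity. The only hypothesis is one circle of symmetries. In the remaining degrees of freedom, the dynamics is arbitrary.

\subsection{Periodic Forcing}
Every autonomous system has such a circle once it is viewed as a time-periodic system, namely translation in time. This gives our first result, which applies to all Hamiltonian flows with compact energy levels.

\begin{mainthm}\label{thm:forcing}
Let $H$ be a smooth proper function on a symplectic manifold $M$ and let $U\subset M$ be a non-empty open set. Then there are arbitrarily $C^\infty$-small functions
\[k:\R/\Z\times M\to\R,\qquad\text{supported in a fixed compact subset of }\R/\Z\times U,\]
such that the time-one map of $H+k$ has a periodic point in $U$.
\end{mainthm}

\noindent The period of the forcing is fixed in advance. By Theorem \ref{thm:herman}, one cannot ask for $k$ to be independent of time.

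\begin{maincor}\label{cor:autonomous}
Let $\phi$ be an autonomous Hamiltonian diffeomorphism of a closed symplectic manifold $M$ and let $p\in M$. Then $p$ is a periodic point of Hamiltonian diffeomorphisms arbitrarily $C^\infty$-close to $\phi$.
\end{maincor}

\begin{remark}
These statements cannot be deduced from a strong closing property, because that property fails in Zehnder's example \cite{Z}. Give $\T^{2n}$ a constant symplectic form for which the Hamiltonian vector-field $v$ of the coordinate $x_1$ is not parallel to a rational vector. Let $H=\sin 2\pi x_1$, and let $f(x_1)\ge0$ be a small bump supported where $dH\neq0$. On the support of $f$, the time-one map of $H+tf$ translates each level of $x_1$ by a non-zero multiple of $v$. It therefore has no periodic points there.
\end{remark}

\subsection{Reeb Flows With A Circle Symmetry}
Our second result is the contact version.

\begin{mainthm}\label{thm:reeb}
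Let $Y$ be a closed connected manifold with a contact form $\alpha$ that is invariant under a non-trivial circle action, and let $U\subset Y$ be a non-empty open set. Then there are arbitrarily $C^\infty$-small functions $f$, supported in $S^1\cdot U$, such that $(1+f)\alpha$ has a closed Reeb orbit meeting $U$.
\end{mainthm}

All of the examples in \cite{CDPT} have such an action. In those examples, the Reeb flow itself lies in a torus of symmetries. In Theorem \ref{thm:reeb}, it may have any growth and any Lyapunov spectrum. For instance, the theorem covers every invariant contact form on a prequantization bundle, and these induce arbitrary Hamiltonian flows on the base. It also covers the unit cotangent bundle of any closed Riemannian manifold with a non-trivial isometric circle action.

\subsection{The General Closing Theorem}
Both results follow from one theorem about Hamiltonian flows with a conserved angular momentum.

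\begin{mainthm}\label{thm:main}
Let $(X,\omega)$ be a connected symplectic manifold with a Hamiltonian circle action generated by $J$, and let $H$ be a smooth invariant function. Suppose that
\[\Sigma=\{H=0,\ J=0\}\]
is a compact regular level of $(H,J)$, and let $U\subset X$ be an open set meeting $\Sigma$. Then there are arbitrarily $C^\infty$-small functions $k$, supported in a fixed compact subset of $S^1\cdot U$, such that $H+k$ has a non-constant periodic orbit of energy $0$ meeting $U$.
\end{mainthm}

\emph{Proof Sketch.} Choose a local section of the flow with coordinates $(x,\psi,\nu)$. Here $x$ is a coordinate on the reduced space, $\psi$ is the angle of the circle action and $\nu$ is its momentum. Perturbations of the form $\nu V(x,\psi)$ vanish on $\Sigma=\{\nu=0\}$. They let us control the angle on $\Sigma$ \emph{without changing the motion of $x$}. Off $\Sigma$, they move $x$ by an amount proportional to $\nu$.

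We follow a long, nearly closed orbit of the reduced system. For almost all of the time we stay exactly on $\Sigma$, so that repeated visits to the support of the perturbation do no harm. We leave $\Sigma$ only for a few short excursions. Each begins with a jump in $\nu$ so tiny that it can be localized away from the rest of the orbit. Since the flow is symplectic, $\nu$ grows while the angle is contracted and shrinks while the angle is expanded. By steering the angle, we amplify $\nu$ until it is large enough to close the gap in $x$, and then we bring it back down. An excursion also displaces $x$ in an uncontrolled direction. We use enough excursions for these displacements to be linearly dependent, and choose the amplitudes so that they cancel.

The steering rests on a dichotomy. Either a small rotation makes the angle gain a full turn in polynomial time, or some point of the orbit is isolated enough for the orbit to be closed directly.

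\begin{remark}[Sources Of The Method]
The positive exponent in Lemma \ref{lem:positive} comes from Herman's subharmonicity method \cite{H83} (see also \cite{AB}). The dichotomy above is a finite-time relative of Johnson's description of spectral gaps by rotation numbers \cite{J}. Sending an attracting direction to a repelling one, as in Lemma \ref{lem:connect}, is a device of Ma\~n\'e and Bochi \cite{B}. The hyperbolic directions are handled as in Katok's closing lemma \cite{K}. The recurrence estimates are of Boshernitzan's type \cite{Bo}.
\end{remark}

\subsection{Further Questions}
We do not settle the smooth closing problem for arbitrary Reeb flows or Hamiltonian diffeomorphisms. Our perturbations break the symmetry, so they do not yield a generic density theorem. The strong closing property in the setting of Theorem \ref{thm:reeb} also remains open. A natural next case is the following.

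\begin{question}
Does Theorem \ref{thm:main} hold for a first integral $J$ whose flow is not periodic?
\end{question}

\subsection*{Outline}
Section \ref{sec:kicks} reduces Theorem \ref{thm:main} to a statement about return maps. Section \ref{sec:cocycle} studies the dynamics of the angle and proves the dichotomy. Section \ref{sec:steer} steers the angle, and Section \ref{sec:close} completes the proof of Theorem \ref{thm:main}. Section \ref{sec:apps} deduces Theorems \ref{thm:forcing} and \ref{thm:reeb} and Corollary \ref{cor:autonomous}.

\section{Kicked Return Maps}\label{sec:kicks}

In this section, we set up the proof of Theorem \ref{thm:main}. We write $B(R)\subset\R^{2d}$ for the open ball of radius $R$, where $\dim X=2d+4$. The letter $C$ denotes constants that may change from line to line.

\subsection{The Section}
We may assume that the action is effective. Its stabilizers on $\Sigma$ are finite. An element of finite order that fixes an open subset of $\Sigma$ also fixes $dH$ and $dJ$, so it has trivial derivative there and is the identity. Thus $U\cap\Sigma$ contains a point with trivial stabilizer.

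Apply the local normal form for a free Hamiltonian circle action near the orbit of this point. Then apply the flow box theorem in the reduced spaces, with $J$ as a parameter. We obtain an invariant neighborhood in $S^1\cdot U$ with coordinates $(x,\varphi,J,t,E)$ such that
\[\omega=\omega_0+dJ\wedge d\varphi+dE\wedge dt\qquad\text{and}\qquad H=E.\]
Here $\varphi\in\R/\Z$, the coordinates $J,t,E$ range over small intervals, and (after rescaling) $x$ ranges over $B(4)$ with $\omega_0$ a constant symplectic form. Let $S=\{t=E=0\}$.

A \emph{kick} is a compactly supported Hamiltonian diffeomorphism $h$ of $S$. A \emph{kicked orbit} follows the flow of $H$ on $H^{-1}(0)$, except that whenever it reaches a point $z\in S$ it continues from $h(z)$.

\begin{setup}
Fix an integer $r\ge3$ and a number $\eta>0$. Fix also a compact set $\{|x|\le2,\ |J|\le J_0\}\subset S$. A kick is \emph{small} if it is a composition of at most six time-one maps of Hamiltonians that are supported in this set and have $C^r$-norm at most $\eta$.
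\end{setup}

Run these Hamiltonians in successive fixed intervals of the coordinate $t$, and cut off in $E$. For $\eta$ small, this gives a function $k$ of $C^r$-norm $O(\eta)$ such that the orbits of $H+k$ of energy $0$ are the kicked orbits. If one of them is periodic and meets $S$, then we can rotate $k$ by the circle action so that it meets $U$. Since $r$ and $\eta$ are arbitrary, Theorem \ref{thm:main} follows once we contradict the next statement.

\begin{assumption}\label{ass}
No small kick has a periodic kicked orbit meeting $S$.
\end{assumption}

\noindent We keep this assumption until the end of Section \ref{sec:close}.

\subsection{The Reduced Dynamics}
Let $D=B(3)$. The flow on $\Sigma$ commutes with the circle action and preserves a finite smooth measure. So its first return map to $\{x\in D\}\subset S\cap\Sigma$ is defined almost everywhere. It acts by rotations on the circle fibers and covers an invertible map $f:D\to D$ that preserves Lebesgue measure. The return time $\varrho$ is integrable and bounded away from $0$. Fix an ergodic component $\mu$ of Lebesgue measure with
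\[\mu(B(1/2))>0\qquad\text{and}\qquad\int\varrho\,d\mu<\infty.\]
We write $x_k=f^k(x)$. The \emph{flow time} from $x_i$ to $x_j$ is $\sum_{i\le k<j}\varrho(x_k)$.

We will use one elementary recurrence estimate. Given $Q$ disjoint measurable sets,
\begin{equation}\label{eq:recurrence}
\mu\{\text{points of these sets that do not return to their own set within $T$ steps}\}\le Q/T.
\end{equation}
Indeed, the exceptional part of each set has $T$ disjoint iterates.

\subsection{M\"obius Kicks}\label{subsec:mobius}
Fix smooth functions $\tau,\chi:B(4)\to[0,1]$. We take $\tau$ supported in $B(2)$ and equal to $1$ on $B(1)$, and $\chi$ supported in $B(1)$ and equal to $1$ on $B(1/2)$. Let $C_0$ be the absolute constant in Lemma \ref{lem:positive} below. A smooth function $\beta$ supported in $B(2)$ is \emph{admissible} if
\[\|\beta\|_{C^r}\le(C_0+3)\|\tau\|_{C^r}.\]

For a positive integer $q$, use the conjugate coordinates
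\[\psi=2\pi q\varphi\qquad\text{and}\qquad\nu=J/2\pi q.\]
All Hamiltonians below are $2\pi$-periodic in $\psi$. A kicked orbit that closes up modulo $2\pi$ in $\psi$ is then periodic, so we regard $\psi$ as a point of $\R/2\pi\Z$. All Hamiltonians are tacitly multiplied by a fixed cutoff in $J$ that equals $1$ near $0$. Our sign convention is that a Hamiltonian $k$ gives $\dot\psi=\partial_\nu k$.

Choose $q$ so large that $\nu\beta(x)$ has $C^r$-norm at most $\eta$, in the original coordinates, for all admissible $\beta$. Then choose $0<s\le1/4$ so small that the same holds for $-s\nu\chi(x)\sin\psi$. Let $h_\beta$ be the time-one map of the first Hamiltonian followed by that of the second. The numbers $q$ and $s$ are now fixed, and we measure distances in the coordinates $(x,\psi,\nu)$.

The kick $h_\beta$ preserves $\{\nu=0\}$ and fixes $x$ there. So the kicked return map on $\Sigma$ is
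\[(x,\psi)\mapsto\big(f(x),F^\beta_x(\psi)\big),\qquad F^\beta_x(\psi)=b(x)+M_x(\psi+\beta(x)).\]
Here $b$ is a measurable real function and $M_x$ is the time-one map of $\dot\psi=-s\chi(x)\sin\psi$. In the variable $z=e^{i\psi}$, the latter is the M\"obius map
\[z\mapsto\frac{z+t}{1+tz},\qquad t=t(x)=\tanh\big(s\chi(x)/2\big).\]
We view $F^\beta_x$ both as a circle map and as an increasing map of $\R$ that commutes with translation by $2\pi$. Along a given orbit, we write
\[F^\beta_{[i,j]}=F^\beta_{x_{j-1}}\circ\dots\circ F^\beta_{x_i}.\]
This map is monotone in $\beta$. Since $|M_x(\psi)-\psi|\le\tau(x)/4$, we also have
\begin{equation}\label{eq:sweep}
F^{\beta+\tau}_{[i,j]}\ge F^\beta_{[i,j]}+\frac12\sum_{i\le k<j}\tau(x_k).
\end{equation}

For a M\"obius circle map $F$, let $\|F\|=\max F'$. This is the square of the norm of a corresponding matrix in $\operatorname{SL}(2,\R)$. After rotating the source and the target, $F$ is given by
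\[\tan(F(\psi)/2)=\|F\|\tan(\psi/2).\]
Let $\rep F$ be the point $0$ of the source and $\att F$ the point $\pi$ of the target. The inverse of $F$ has the same norm, with these two points exchanged. If $\dist(\psi,\rep F)\ge\gamma$, then
\begin{equation}\label{eq:mobius}
F'(\psi)\le\frac{C}{\|F\|\gamma^2}\qquad\text{and}\qquad\dist(F(\psi),\att F)\le\frac{C}{\|F\|\gamma}.
\end{equation}
We also recall the identity
\begin{equation}\label{eq:chord}
|e^{iF(\psi_1)}-e^{iF(\psi_2)}|^2=F'(\psi_1)F'(\psi_2)\,|e^{i\psi_1}-e^{i\psi_2}|^2.
\end{equation}

\subsection{Local Estimates}
The map $f$ is only piecewise smooth. The next lemma shows that this causes no difficulty.

\begin{lemma}\label{lem:local}
There is a constant $C$ with the following property. Let $\beta$ be admissible and let $t$ be the flow time from $x$ to $x_m$, where $m\ge1$. Consider an $h_\beta$-kicked orbit starting within $e^{-Ct}$ of the circle $\{x\}\times S^1\times\{0\}$. This orbit crosses $S$ near the circles over $x_1,\dots,x_m$ in turn, and its other crossings in the meantime have $|x|>2$. The maps from the initial point to these $m$ crossings are symplectic and have $C^2$-norm at most $e^{Ct}$.
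\end{lemma}

\begin{proof}
Apply Gronwall's inequality on a compact neighborhood of $\Sigma$. The kicks are uniformly bounded in $C^2$, they preserve the reference circles, and there are $O(t)$ of them. If the nearby orbit crosses $S$ with $|x|\le2$, then the reference orbit crosses $S$ over $D$ at nearly the same time.
\end{proof}

We write $Df$ for the derivative in $x$ of these local maps on $\{\nu=0\}$. Thus $\log\|Df^{\pm1}\|\le C\varrho$.

\begin{lemma}\label{lem:kicks}
Let $R>0$ be small and let $\delta\le R/4$.
\begin{itemize}
\item[(a)] \emph{(Jumps)} Let $z,z'$ lie within $\delta$ of a point $(x,\psi,0)$ with $|x|\le3/2$. Then some Hamiltonian supported in the $R$-ball about that point, of $C^r$-norm at most $C\delta R^{-r}$, moves $z$ to $z'$ in time one. If $z$ and $z'$ differ only in $x$, we may instead take it to be independent of $\psi$ and supported over the $R$-ball about $x$.
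\item[(b)] \emph{(Linear Kicks)} Let $z=(x,\psi,\nu)$ with $|x|\le3/2$ and $\nu$ small, and let $|u|,|a|,|\gamma|\le\delta$. Then $z$ can be moved to $(x+\nu u,\psi+\gamma,e^a\nu)$ by three time-one maps. Their Hamiltonians are supported over the $R$-ball about $x$ and have $C^r$-norm at most $C\delta R^{-r}$. They preserve $\{\nu=0\}$, where they fix the $x$-coordinate and act on the angle by M\"obius maps.
\end{itemize}
\end{lemma}

\begin{proof}
For (a), cut off a linear function. For (b), let $(x',\psi',\nu')$ be the variables. Use the Hamiltonians
\[\pm\nu'\omega_0(u,x'-x),\qquad-a\nu'\sin(\psi'-\psi)\qquad\text{and}\qquad\gamma\nu'\]
in this order, each multiplied by a cutoff in $x'$. The first moves $x'$ along $u$. It does not change the angle of our point, since $\omega_0(u,x'-x)$ vanishes along the way.
\end{proof}

\section{The Angular Cocycle}\label{sec:cocycle}

In this section, we study the cocycle $F^\beta$ and derive two consequences of Assumption \ref{ass}.

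\subsection{A Positive Exponent}
By the subadditive ergodic theorem, the limit
\[L(\theta)=\lim_{n\to\infty}\frac1n\log\|F^{\theta\tau}_{[0,n]}\|\]
exists and is constant for $\mu$-almost every $x$.

\begin{lemma}\label{lem:positive}
There is an absolute constant $C_0$, independent of $q$ and $s$, such that
\[\int_{-C_0}^{C_0}L(\theta)\,d\theta>0.\]
\end{lemma}

\begin{proof}
Fix $x$ and $n$. Put $t_k=t(x_k)\in[0,1/2]$ and $Q=\sum_{k<n}t_k^2$. For $\operatorname{Im}\theta\ge0$, define points of the unit disk by
\[z_0=0,\qquad w_k=e^{i\theta\tau(x_k)}z_k,\qquad z_{k+1}=e^{ib(x_k)}\frac{w_k+t_k}{1+t_kw_k}.\]
The function
\[u(\theta)=\sum_{k<n}\log\frac{|1+t_kw_k|^2}{1-t_k^2}\]
is bounded and harmonic on the upper half plane, and continuous up to the boundary. For real $\theta$, the sum telescopes to $-\log(1-|z_n|^2)$. Since $\|F^{\theta\tau}_{[0,n]}\|=(1+|z_n|)/(1-|z_n|)$, we get
\[0\le u(\theta)\le\log\|F^{\theta\tau}_{[0,n]}\|\qquad\text{for }\theta\in\R.\]

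Now let $\operatorname{Im}\theta=3$. If $t_k\ne0$ then $\tau(x_k)=1$. So consecutive indices $k<k'$ with $t_k,t_{k'}\neq0$ satisfy $|w_{k'}|\le e^{-3}(|w_k|+t_k)$. Iterating and applying Cauchy--Schwarz gives $\sum t_k|w_k|\le Q/(e^3-1)$. It follows that
\[Q/2\le u(\theta)\le3Q\qquad\text{when }\operatorname{Im}\theta=3.\]
By the Poisson formula and the upper bound, the integral of $u$ over any real interval of length $1$ is at most $10\pi Q$. Hence, for an absolute constant $C_0$, the region $|\theta|>C_0$ contributes at most $Q/4$ to the Poisson integral for $u(3i)$. The lower bound then gives $\int_{-C_0}^{C_0}u\ge Q$. Integrate over $x$, divide by $n$ and let $n\to\infty$ to obtain $\int_{-C_0}^{C_0}L\ge\int t^2\,d\mu>0$.
\end{proof}

Fix $\lambda>0$ such that $\Theta=\{\theta\in[-C_0,C_0]:L(\theta)>\lambda\}$ has positive measure.

\subsection{Winding}
The next lemma is the dichotomy from the introduction. Under Assumption \ref{ass}, a small increase of $\beta$ must produce a full extra turn along every nearly closed orbit segment.

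\begin{lemma}\label{lem:wind}
For every $A_0$ there are $K_0,\Delta_0>0$ with the following property. Let $x\in B(1)$, $m\ge1$ and $0<\gamma\le\Delta\le\Delta_0$. Let $\beta\le\beta'$, where $\beta$ and $\beta'+\theta\tau$ are admissible for all $\theta\in[0,1]$. Suppose that
\begin{itemize}
\item[(a)] $\|F^\beta_{[0,m]}\|\ge\Delta^{-3}$, and the flow time from $x$ to $x_m$ is at most $A_0\log(1/\Delta)$;
\item[(b)] $\beta'-\beta\ge\Delta$ at $x$ and at $x_m$;
\item[(c)] $|x_k-x|\ge\gamma$ for $1\le k\le m$.
\end{itemize}
If $x_i$ and $x_j$ lie within $\gamma^{K_0}$ of $x$ and $\sum_{i\le k<j}\tau(x_k)\ge4\pi$, then
\[F^{\beta'}_{[i,j]}\ge F^\beta_{[i,j]}+2\pi\qquad\text{on all of }\R.\]
\end{lemma}

\begin{proof}
Let $F=F^\beta_{[0,m]}$ and $\psi_*=\rep F-\Delta/2$. Let $\mathcal B$ be the ball of radius $R=\gamma^{K_1}$ about $(x,\psi_*)$. By (a) and Lemma \ref{lem:local}, we can choose $K_1=K_1(A_0)\ge2$ as follows. Any base orbit starting within $R$ of $x$ follows $x,\dots,x_m$ within $\gamma^2$, and its circle map for $\beta$ is within $\gamma^2$ of $F$. Set $K_0=K_1(r+1)^2$.

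\emph{Step 1 - Each visit to $\mathcal B$ gains a turn.} Let $\beta''\ge\beta'$ and $(x_k,\psi)\in\mathcal B$. Let $k'$ be the index at which the orbit arrives near $x_m$. By (b), we have $\beta''-\beta\ge0.9\Delta$ at $x_k$ and $x_{k'}$. The points $\psi$ and $\psi+0.9\Delta$ lie on opposite sides of $\rep F$, at distance at least $\Delta/4$ from it. So monotonicity and (\ref{eq:mobius}) give
\[F^{\beta''}_{[k,k']}(\psi)\ge F^\beta_{[k,k']}(\psi+0.9\Delta)\ge F^\beta_{[k,k']}(\psi)+2\pi-C\Delta^2.\]
The extra rotation at $x_{k'}$ exceeds the error $C\Delta^2$. Therefore
\[F^{\beta''}_{[k,k'+1]}(\psi)\ge F^\beta_{[k,k'+1]}(\psi)+2\pi.\]
By (c), the next visit to $\mathcal B$ occurs at time $k'+1$ or later. The gains from successive visits thus add up.

\emph{Step 2 - Few visits let us close the orbit.} Suppose that the conclusion fails at some point. Then $F^{\beta'}_{[i,j]}(\psi_*)<F^\beta_{[i,j]}(\psi_*)+4\pi$, by monotonicity and periodicity. By (\ref{eq:sweep}), there is a least $\theta\in[0,1]$ such that $\beta''=\beta'+\theta\tau$ satisfies $F^{\beta''}_{[i,j]}(\psi_*)\in\psi_*+2\pi\Z$. For this $\theta$,
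\[F^{\beta''}_{[i,j]}(\psi_*)<F^\beta_{[i,j]}(\psi_*)+6\pi.\]
The $\beta''$-trajectory of $(x_i,\psi_*)$ visits $\mathcal B$ at times $i$ and $j$. By Step 1, it makes at most one visit in between.

Suppose that there is such a visit, within $R^{r+1}$ of the center. Then send it to $(x_i,\psi_*)$ by a jump supported in the $R$-ball. Otherwise, send the point at time $j$ to $(x_i,\psi_*)$ by a jump supported in the $R^{r+1}$-ball. In both cases the Hamiltonian in Lemma \ref{lem:kicks}(a) has norm at most $CR$, and its support misses the rest of the segment being closed. This jump followed by $h_{\beta''}$ is a small kick with a periodic orbit, contrary to Assumption \ref{ass}.
\end{proof}

\subsection{Polynomial Separation}
As a first application, we rule out very fast recurrence.

\begin{lemma}\label{lem:separation}
For $\mu$-almost every $x\in B(1)$, there is an $A$ such that $|x_k-x|\ge(1+|k|)^{-A}$ for all $k\ne0$.
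\end{lemma}

\begin{proof}
The point $x$ is not periodic. Otherwise (\ref{eq:sweep}), applied to a multiple of the period, would give a periodic orbit for some $h_{\theta\tau}$. Set
\[e(T)=\max_{0<|k|\le T}\log^+\frac1{|x_k-x|}.\]

Let $T$ be large and let $\Delta=T^{-2}$. By the ergodic theorem, we can choose $m$ between $6\lambda^{-1}\log T$ and $7\lambda^{-1}\log T$ with $x_m\in B(1)$. The flow time from $x$ to $x_m$ is $O(\log T)$. By Fubini's theorem, for almost every $x$ and all large $T$, the set of $\theta\in\Theta$ with $\|F^{\theta\tau}_{[0,m]}\|\ge\Delta^{-3}$ has at least half the measure of $\Theta$.

Let $I$ be $[0,T]$ or $[-T,0]$. The monotone function $g(\theta)=F^{\theta\tau}_I(0)$ increases by $O(T)$ on $[-C_0,C_0+1]$. Hence
\[\int_{-C_0}^{C_0}\big(g(\theta+\Delta)-g(\theta)\big)\,d\theta=O(1/T).\]
So some $\theta$ in the above set has $g(\theta+\Delta)-g(\theta)<2\pi$. Apply Lemma \ref{lem:wind} with $\beta=\theta\tau$, $\beta'=(\theta+\Delta)\tau$ and $\gamma=\Delta e^{-e(m)}$. Its conclusion fails on $I$, so $|x_{\pm T}-x|>\gamma^{K_0}$. We have shown that, for all large $T$,
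\[e(T)\le C+K_0\big(2\log T+e(7\lambda^{-1}\log T)\big).\]
By induction, $e(T)=O(\log T)$.
\end{proof}

\subsection{Regular Points}
Fix $\theta_0\in\Theta$. Write $\beta_0=\theta_0\tau$ and $L=L(\theta_0)$. Oseledets' theorem (see \cite{BP}) applies to $F^{\beta_0}$ and to $Df$. Let
\[\R^{2d}=E^s\oplus E^c\oplus E^u\]
be the splitting for $Df$ into negative, zero and positive exponents. Decrease $\lambda$ so that it is smaller than the absolute value of every non-zero exponent.

\begin{lemma}\label{lem:P}
There are $A\ge1$ and a compact set $P\subset B(1)$ with $\mu(P)>0$, on which the splitting is continuous and the following hold uniformly in $x\in P$. In \emph{(P3)} and \emph{(P4)}, we take $-m\le i\le j\le m$ and $m\to\infty$.
\begin{itemize}
\item[(P1)] $|x_k-x|\ge(1+|k|)^{-A}$ for $k\neq0$.
\item[(P2)] For all small $\delta$, there is $0<T\le\delta^{-2d-1}$ with $|x_T-x|\le\delta$ and $\sum_{0\le k<T}\tau(x_k)\ge4\pi$.
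\item[(P3)] The flow time from $x_i$ to $x_j$ is $(j-i)\int\varrho\,d\mu+o(m)$, and $\log\|F^{\beta_0}_{[i,j]}\|=(j-i)L+o(m)$.
\item[(P4)] The projections of the splitting at $x_i$ have norm at most $e^{o(m)}$. Between $x_i$ and $x_j$, the derivative on $E^s$ and the inverse derivative on $E^u$ have norm at most $e^{-\lambda(j-i)+o(m)}$. On $E^c$, both have norm at most $e^{o(m)}$.
\end{itemize}
\end{lemma}

\begin{proof}
Each property holds at almost every point of $B(1)$. For (P1), this is Lemma \ref{lem:separation}. For (P2), apply (\ref{eq:recurrence}) to dyadic partitions and use Borel--Cantelli, noting that $T\to\infty$ as $\delta\to0$. Properties (P3) and (P4) follow from the theorems of Birkhoff and Oseledets. Now apply the theorems of Egorov and Lusin.
\end{proof}

\begin{lemma}\label{lem:stable}
Let $c>0$. If $m$ is large, $x\in P$ and $|\beta-\beta_0|\le e^{-cm}$, then $F^\beta_{[0,m]}$ and $F^\beta_{[-m,0]}$ have norm at least $e^{\lambda m}$.
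\end{lemma}

\begin{proof}
In terms of matrices, changing $\beta_0$ to $\beta$ inserts $m$ factors of the form $\operatorname{Id}+O(e^{-cm})$. Expand the product and apply (P3) to each unperturbed sub-product. The total change is at most
\[e^{mL/2+o(m)}\big((1+e^{-cm+o(m)})^m-1\big)=e^{mL/2-cm+o(m)}.\]
The unperturbed matrix has norm $e^{mL/2+o(m)}$, and $L>\lambda$.
\end{proof}

\section{Steering The Angle}\label{sec:steer}

In this section, we construct a trajectory of the angle that alternates between long periods of contraction and expansion. We may only use corrections of polynomially small size.

\begin{setup}\label{setup:steer}
Set
\[N=2d+1\qquad\text{and}\qquad K=r(A+1)+1.\]
Let $P_1\subset P$ be a set of positive measure on which the Birkhoff averages of the indicator of $P$ converge uniformly. Fix a $\mu$-typical point $x\in P$. A \emph{site} is an integer $k$ with $x_k\in P$. Let $n$ be a large integer. All asymptotic notation now refers to $n\to\infty$.

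A \emph{chain} between two sites is a trajectory of the maps $F^\beta_{x_k}$ that may jump by $O(n^{-K})$ at each site, including the two ends. Its \emph{derivative} is the product of the derivatives of these maps along it.
\end{setup}

Return times to $P$ are integrable. By the ergodic theorem for their truncations,
\begin{equation}\label{eq:gaps}
\text{any $o(n)$ gaps between consecutive sites in $[-Cn,Cn]$ have total length $o(n)$.}
\end{equation}
Likewise, consecutive visits to $P_1$ in this range are $o(n)$ apart. We also use the following pigeonhole principle.
\begin{itemize}
\item[$(*)$] Suppose that a set of integers has density at least $\mu(P)/2$ in an interval much longer than $\ell$. Then two of its elements differ by a number in $[\ell,C\ell]$, where $C$ depends only on $\mu(P)$.
\end{itemize}

\subsection{Connectors}
An interval between two sites is a \emph{connector} if any initial angle can be joined to any final angle by a chain over that interval.

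\begin{lemma}\label{lem:connect}
There is $c>0$ such that, for all large $n$, some admissible $\beta$ with $\|\beta-\beta_0\|_{C^r}\le n^{-c}$ has connectors
\[I_j\subset[2jn,\,2jn+o(n)]\qquad\text{for }j=1,\dots,N.\]
\end{lemma}

\begin{proof}
Define scales by $n_N=\sqrt n$ and $n_j=n_{j-1}^{K_2}$, where $K_2>2$ is a large constant chosen below. We start from $\beta=\beta_0$ and construct the connectors one at a time. Each step changes $\beta$ by $O(n_0^{-3})$ in $C^r$. Thus Lemma \ref{lem:stable} applies throughout to intervals that start at a site and have length comparable to $\log n$.

Suppose that $I_1,\dots,I_{j-1}$ have been constructed, with $|I_i|\le2n_i$. Let $p\ge2jn$ be the first time with $x_p\in P_1$.

\emph{Step 1 - The two ends.} By $(*)$, there are intervals between sites
\[I^-\subset[p,\,p+n_{j-1}]\qquad\text{and}\qquad I^+\subset[p+n_j,\,p+2n_j]\]
whose lengths are at least $3K\lambda^{-1}\log n$ and at most $C\log n$. The maps $F^\pm=F^\beta_{I^\pm}$ have norm at least $n^{3K}$. Let $I^0$ be the interval between them, and let $I_j=I^-\cup I^0\cup I^+$.

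It suffices to arrange that
\begin{equation}\label{eq:match}
F^\beta_{I^0}(\att F^-)=\rep F^+.
\end{equation}
Indeed, any initial angle can jump to distance at least $n^{-K}$ from $\rep F^-$. By (\ref{eq:mobius}), it then arrives within $Cn^{-2K}$ of $\att F^-$, and can jump onto that point. The same argument in reverse time joins $\rep F^+$ to any final angle.

\emph{Step 2 - Room to perturb.} Let $Z$ be the set of points $x_k$ with $k$ in $I^\pm$ or in an earlier connector. It has $O(n_{j-1})$ elements. Put
\[R=n_{j-1}^{-3A}\qquad\text{and}\qquad\Delta=R^{r+1}.\]
By (P1), the sites in $[p+n_{j-1},\,p+n_{j-1}^2]$ give points more than $2R$ apart. So all but $O(n_{j-1})$ of these points are farther than $R$ from $Z$. By $(*)$, two of the remaining sites $k<k'$ satisfy
\[3\lambda^{-1}\log(1/\Delta)\le k'-k\le C\log(1/\Delta).\]
Choose $\zeta\ge0$ supported in the $R$-balls about $x_k$ and $x_{k'}$, equal to $1$ at their centers, with $\|\zeta\|_{C^r}\le CR^{-r}$. Adding a multiple of $\zeta$ to $\beta$ changes neither $F^\pm$ nor the earlier connectors.

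\emph{Step 3 - Matching.} Apply Lemma \ref{lem:wind} at the point $x_k$, with $m=k'-k$, $\beta'=\beta+\Delta\zeta$ and $\gamma=\Delta$. Its hypotheses follow from Lemma \ref{lem:stable}, (P1) and (P3). The constant $A_0$, and hence $K_0$, does not depend on $K_2$.

By (P2), the orbit of $x_k$ returns within $\Delta^{K_0}$ of $x_k$ in at most $\Delta^{-K_0(2d+1)}$ steps. This is a power of $n_{j-1}$ that does not depend on $K_2$. So if $K_2$ is large, the returning segment lies in $I^0$. Lemma \ref{lem:wind} and monotonicity give
\[F^{\beta+\Delta\zeta}_{I^0}\ge F^\beta_{I^0}+2\pi.\]
By continuity, (\ref{eq:match}) holds after replacing $\beta$ with $\beta+t\zeta$ for some $t\in[0,\Delta]$. This change has $C^r$-norm at most $CR=O(n_0^{-3})$.
\end{proof}

\subsection{Contraction And Expansion}
Fix $\beta$ as in Lemma \ref{lem:connect}.

\begin{lemma}\label{lem:contract}
Let $i<j$ be sites in $[0,(2N+3)n]$ with $j-i\ge n/2$. Every angle is the start of a chain over $[i,j]$ with derivative at most $e^{-\lambda n/4}$. Every angle is the end of a chain over $[i,j]$ with derivative at least $e^{\lambda n/4}$.
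\end{lemma}

\begin{proof}
Let $\ell=\lceil7K\lambda^{-1}\log n\rceil$. At a site $k$, jump to distance at least $n^{-K}$ from $\rep F^\beta_{[k,k+\ell]}$. By Lemma \ref{lem:stable} and (\ref{eq:mobius}), the derivative over the next $\ell$ steps is at most
\[Cn^{2K}e^{-\lambda\ell}\le e^{-2\lambda\ell/3}.\]
Continue to the next site and repeat, until fewer than $\ell$ steps remain before $j$. The steps outside these blocks lie in $O(n/\ell)$ gaps between sites, apart from the last $\ell$ steps. By (\ref{eq:gaps}) there are $o(n)$ of them, and each has derivative at most $e^s$. The total derivative is thus at most $e^{-\lambda n/3+o(n)}$. The second claim follows in the same way, by running backward from $j$.
\end{proof}

For $-1\le i\le2N+2$, let $k_i$ be the first site with $k_i\ge in$. Thus $k_0=0$ and $k_i=in+o(n)$. We call these sites \emph{landmarks}.

\begin{prop}\label{prop:chain}
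There is a chain over $[0,k_{2N+1}]$ with the following properties, where $\psi_k$ denotes its angle at time $k$ after any jump.
\begin{itemize}
\item[(a)] Its derivative over $[0,k_1]$ is at most $e^{-\lambda n/4}$.
\item[(b)] For $1\le j\le N$, define positive numbers $w^j_k$ for $k_{2j-1}\le k\le k_{2j+1}$ by
\[w^j_{k+1}=w^j_k\big/(F^\beta_{x_k})'(\psi_k)\qquad\text{and}\qquad\max_kw^j_k=1.\]
Then $w^j_k\le e^{-\lambda n/4}$ at both ends of this interval, and $w^j_k\ge e^{-o(n)}$ at some interior site.
\end{itemize}
\end{prop}

\begin{proof}
Take a contracting chain over $[0,k_1]$, and choose arbitrary angles at $k_3,k_5,\dots,k_{2N+1}$. For each $j$, take a contracting chain from $k_{2j-1}$ to the start of $I_j$, and an expanding chain from the end of $I_j$ to $k_{2j+1}$. Join the two over the connector $I_j$. This gives (a) and the bounds at the ends in (b). The maximum of $w^j$ is attained within $o(n)$ steps of a site, which gives the last claim.
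\end{proof}

\section{Closing The Orbit}\label{sec:close}

In this section, we construct a small kick with a periodic orbit, contradicting Assumption \ref{ass}.

\subsection{A Nearly Closed Orbit}
We use the following exponentially small scales:
\[\eps=e^{-\kappa n},\qquad R=\eps^{K'(A+1)},\qquad\sigma=R^{r+1},\qquad\text{where }K'=4d(2N+4)+2.\]
The constant $\kappa>0$ is chosen so small that
\begin{equation}\label{eq:kappa}
e^{-\lambda n/8}\le\sigma^{2r+1}.
\end{equation}
It does not depend on $x$. So we may assume that the point in Setup \ref{setup:steer} satisfies the next lemma.

\begin{lemma}\label{lem:return}
For almost every $x\in P$ and all large $n$, there is $0<T\le\eps^{-K'}$ such that
\[T+k_i\text{ is a site}\qquad\text{and}\qquad|x_{T+k_i}-x_{k_i}|\le\eps^2\qquad\text{for every landmark }k_i.\]
\end{lemma}

\begin{proof}
Divide $D$ into $O(\eps^{-4d})$ cells of diameter at most $\eps^2$. Consider the points of $P$ whose landmarks satisfy $|k_i-in|\le n$. Classify them by the integers $k_i$ and the cells containing the points $x_{k_i}$. For large $n$, there are at most $\eps^{1-K'}$ classes. By (\ref{eq:recurrence}), the points that do not return to their class within $\eps^{-K'}$ steps have measure $O(\eps)$. This is summable in $n$, so Borel--Cantelli applies.
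\end{proof}

By (P1), $T$ is exponentially large in $n$. Write $k_-=k_{-1}$ and $k_+=k_{2N+2}$. We divide the segment $x_0,\dots,x_T$ into two parts. The \emph{long arc} consists of the points $x_k$ with $k_+\le k\le T+k_-$. The \emph{window} is the sequence
\[y_k=x_{T+k}\quad\text{for }k_-\le k<0,\qquad y_k=x_k\quad\text{for }0\le k\le k_+.\]
Applying (P1) at both $x_{k_i}$ and $x_{T+k_i}$, we find that
\begin{equation}\label{eq:isolated}
|y_{k_i}-y_k|\ge n^{-A}/C\qquad\text{for every landmark }k_i\text{ and all }k\ne k_i\text{ in }[k_-,k_+].
\end{equation}
Also by (P1), each end of the long arc is at distance at least $10R$ from its other points.

We will leave the base orbit unchanged on the long arc, and correct it in the window.

\subsection{The Linear Problem}
Let $\mathcal K$ consist of the integers in $[k_-,0)$ and the sites in $[0,k_+]$. For $k\in\mathcal K$ with $k<k_+$, let $k'$ denote the next element of $\mathcal K$. Let $G_k$ be the local $h_\beta$-kicked map from time $k$ to time $k'$. By Lemma \ref{lem:local}, (P3) and (\ref{eq:gaps}), it is defined within $e^{-o(n)}$ of $\{y_k\}\times S^1\times\{0\}$ and has $C^2$-norm at most $e^{o(n)}$.

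Put $A_k=Df^{k'-k}(y_k)$, and define weights
\[W_k=\max\big(\sigma,\ \eps\,e^{-\lambda\dist(k,[-1,k_{2N+1}])}\big).\]
By (\ref{eq:kappa}), we have $W_{k_\pm}=\sigma$.

\begin{lemma}\label{lem:linear}
Let $k_*\in(0,k_{2N+1}]$ be a site. There is a linear map assigning to each sequence $(e_k)$ a sequence $(v_k)$ and a vector $u\in E^c(y_{k_*})$ such that
\begin{equation}\label{eq:linear}
v_{k'}=A_kv_k+e_k+\mathbf 1_{k'=k_*}\,u.
\end{equation}
This map has norm at most $e^{o(n)}$ in the sup norm. Moreover, if $|e_k|\le W_k$ for all $k$, then $|v_k|\le e^{o(n)}W_k$ for all $k$.
\end{lemma}

\begin{proof}
First take $u=0$. Solve separately on $[k_-,0]$ and $[0,k_+]$, using the splittings along the orbits of $x_T$ and $x_0$, respectively. On each interval, solve for the stable and center components forward from zero at the left end. Solve for the unstable component backward from zero at the right end.

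The two values at time $0$ may differ. The splitting is continuous on $P$, so
\[\R^{2d}=E^u(x_T)\oplus E^c(x_0)\oplus E^s(x_0)\]
with bounded projections. We can thus remove the difference by adding homogeneous solutions. On the left we add one through $E^u(x_T)$, and on the right one through $E^c(x_0)\oplus E^s(x_0)$. Finally, choose $u$ so that the center component vanishes at $k_+$. Each component is a sum of $O(n)$ terms, and (P4) gives the bound in the sup norm.

It remains to check the weighted bound where $W_k<\eps$. For $k<-1$, the stable and center components of $v_k$ involve only those $e_j$ with $j<k$, and these have $W_j\le W_k$. The unstable component is a sum of contributions from times $j\in[k,0]$, each damped by $e^{-\lambda(j-k)+o(n)}$. Since $W_j\le e^{\lambda|j-k|}W_k$, the bound follows. The case $k>k_{2N+1}$ is symmetric, because the center and unstable components vanish at $k_+$.
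\end{proof}

\subsection{Proof Of Theorem \ref{thm:main}}
Suppose first that $E^c\neq0$. The easier case $E^c=0$ is treated in Step 6.

\vspace{3pt}

\emph{Step 1 - Amplitudes.} Given $a=(a_1,\dots,a_N)$ with $|a_j|\le1$, prescribe the momentum in the window by
\[\nu_k=\eps\,a_jw^j_k\quad\text{for }k_{2j-1}\le k<k_{2j+1},\qquad\nu_k=0\quad\text{otherwise}.\]
Take the angles $\psi_k$ from Proposition \ref{prop:chain}. Outside $[0,k_{2N+1}]$ we set $\psi_k=0$. This choice will not matter, since $\nu_k=0$ there. We seek points $z_k=(\xi_k,\psi_k,\nu_k)$ with $\xi_k=y_k+v_k$ such that
\begin{equation}\label{eq:base}
\xi_{k'}=\pi_xG_k(z_k)+\mathbf 1_{k'=k_*}\,u,
\end{equation}
where $\pi_x$ is the projection to the $x$-coordinate. By Taylor's theorem, this is (\ref{eq:linear}) with
\[e_k=\nu_kg_k+Q_k(v_k),\qquad g_k=\partial_\nu\pi_xG_k(y_k,\psi_k,0).\]
Here $|g_k|\le e^{o(n)}$, and the remainder satisfies
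\begin{equation}\label{eq:remainder}
|Q_k(v)|\le e^{o(n)}(|v|^2+\nu_k^2)+\mathbf 1_{k=-1}\,\eps^2,\qquad\|DQ_k(v)\|\le e^{o(n)}(|v|+|\nu_k|).
\end{equation}
The term $\eps^2$ accounts for the gap $x_T-x_0$.

Apply Lemma \ref{lem:linear} to $e_k=\nu_kg_k$, with $k_*=k_{2N+1}$. The resulting $u$ depends linearly on $a$, and $N>2d$. So we can choose $a$ with
\[\max_j|a_j|=1\qquad\text{and}\qquad u=0.\]
Fix this $a$, and let $v^1$ be the corresponding solution. It satisfies $|v^1_k|\le e^{o(n)}W_k$.

We now change the choice of $k_*$. By Proposition \ref{prop:chain}(b), there is a site $k_*$, which is not a landmark, with
\begin{equation}\label{eq:top}
|\nu_{k_*}|\ge e^{-o(n)}\eps.
\end{equation}

\emph{Step 2 - The nonlinear equation.} Choose a unit vector in
\[\big(E^c(x_T)\oplus E^u(x_T)\big)\cap\big(E^c(x_0)\oplus E^s(x_0)\big).\]
This space has dimension $\dim E^c$ and is close to $E^c(x_0)$. Let $v^2$ be the solution of $v_{k'}=A_kv_k$ with this value at $0$. By (P4), we have $|v^2_k|\le e^{o(n)}$ for all $k$, and $|v^2_k|\ge e^{-o(n)}$ for $k\ge0$.

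For a parameter $t\in[0,\sigma]$, we look for a solution of the form
\[v=v^1+tv^2+v^3\qquad\text{with}\qquad|v^3_k|\le W_k.\]
For such $v$, (\ref{eq:remainder}) gives $|Q_k(v_k)|\le e^{o(n)}\eps W_k$. Consider the map sending $v^3$ to the solution in Lemma \ref{lem:linear} for $e_k=Q_k(v_k)$. It preserves the set $\{|v^3_k|\le W_k\}$. In the sup norm, it has Lipschitz constant $e^{o(n)}\eps$ with respect to both $v^3$ and $t$. Its fixed point solves (\ref{eq:base}), and
\begin{equation}\label{eq:bounds}
|v_k|\le e^{o(n)}\eps,\qquad|v_{k_\pm}|\le e^{o(n)}\sigma,\qquad|u|\le e^{o(n)}\eps^2.
\end{equation}
Moreover, $|\xi_k(t)-\xi_k(t')|\ge e^{-o(n)}|t-t'|$ for $k\ge0$.

\vspace{3pt}

\emph{Step 3 - Isolating the landmarks.} Fix $0\le i\le2N+1$ and a point of the long arc. The parameters $t$ for which $\xi_{k_i}$ lies within $2\sigma^2$ of this point form a set of diameter at most $e^{o(n)}\sigma^2$. The union of all these sets has measure at most $e^{o(n)}\eps^{-K'}\sigma^2<\sigma$. Fix $t\in[0,\sigma]$ outside this union.

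\vspace{3pt}

\emph{Step 4 - Linear kicks.} For each site $k'\in(0,k_{2N+1}]$, with predecessor $k$, let $z^-_{k'}=G_k(z_k)$. We compare this point with $z_{k'}$.

The $x$-coordinates agree, except for the difference $u$ at $k_*$. The angles differ by $O(n^{-K})+e^{o(n)}\eps$. For the momentum, note that $G_k$ is symplectic and preserves $\{\nu=0\}$, whose characteristic direction is $\partial_\psi$. Hence $\partial_\nu(\nu\circ G_k)$ is the reciprocal of $\partial_\psi(\psi\circ G_k)$ on $\{\nu=0\}$. So if $k_{2j-1}\le k<k_{2j+1}$, the momentum of $z^-_{k'}$ is
\begin{equation}\label{eq:momentum}
\eps\,a_jw^j_{k'}\big(1+O(e^{o(n)}\eps)\big).
\end{equation}
If $k<k_1$, it is zero. Finally, $|u/\nu_{k_*}|\le e^{o(n)}\eps$ by (\ref{eq:top}) and (\ref{eq:bounds}).

We may therefore apply Lemma \ref{lem:kicks}(b), with radius $n^{-A-1}$ and $\delta=O(n^{-K})$, to move $z^-_{k'}$ to $z_{k'}$. When $k'$ is a landmark, we correct only the angle. By (P1), the supports for different sites are disjoint. Each of them also stays at distance $n^{-A}/C$ from the points $y_k$ at all other times $k\in[0,k_+]$.

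Combining these corrections gives a kick $h_{\mathrm{lin}}$. It is generated by three Hamiltonians of $C^r$-norm
\[O(n^{-K+r(A+1)})=O(1/n).\]
Its support may meet the long arc and the negative half of the window. There the orbit will have $\nu=0$, so $h_{\mathrm{lin}}$ changes only its angle.

\vspace{3pt}

\emph{Step 5 - Jumps.} The final kick has the form $h=h_\beta\circ h_{\mathrm{lin}}\circ h_{\mathrm{jump}}$. Here $h_{\mathrm{jump}}$ consists of one jump at each landmark, as in Lemma \ref{lem:kicks}(a). At $k_\pm$, we use a ball of radius $R$ centered over $y_{k_\pm}$. At every other landmark $k_i$, we use a ball of radius $\sigma^2$ centered over $\xi_{k_i}$.

The base path will follow the long arc exactly. In the window it will pass through the points $\xi_k$, so it stays within $e^{o(n)}\eps$ of the points $y_k$. By (\ref{eq:isolated}), the sentence following it, and Step 3, the projection of each ball meets this path only at its own landmark. We can thus define the jumps one after another as we follow the orbit.

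Start at $z_{k_{2N+1}}$, just before $h_\beta$ is applied. This point has $\nu=0$, so the orbit arrives over $\xi_{k_+}$. Jump in $x$ to $y_{k_+}$, and follow the long arc to $y_{k_-}$. Jump in $x$ to $\xi_{k_-}$. By (\ref{eq:bounds}), these two jumps have norm at most $e^{o(n)}\sigma R^{-r}=e^{o(n)}R$. The orbit now arrives at $(\xi_0,\hat\psi,0)$ for some angle $\hat\psi$, over which we have no control.

We remove the dependence on $\hat\psi$ between times $0$ and $k_1$. Let $\Phi$ be the map of angles along our base path between these times, for the kick $h_\beta\circ h_{\mathrm{lin}}$. It is a M\"obius map. By Step 4, it sends $\psi_0$ to the angle of $z^-_{k_1}$. Each factor of $\Phi'(\psi_0)$ agrees with the corresponding factor for the chain up to a relative error $e^{o(n)}\eps$. So Proposition \ref{prop:chain}(a) gives
\[\Phi'(\psi_0)\le2e^{-\lambda n/4}\qquad\text{and hence}\qquad\|\Phi\|\ge e^{\lambda n/4}/2.\]
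At time $0$, jump by at most $2e^{-\lambda n/8}$ to an angle $\tilde\psi$ at distance at least $e^{-\lambda n/8}$ from $\rep\Phi$. Then $\Phi'(\tilde\psi)\le C$ by (\ref{eq:mobius}). By (\ref{eq:chord}),
\[\dist\big(\Phi(\tilde\psi),\Phi(\psi_0)\big)\le Ce^{-\lambda n/8}.\]
At time $k_1$, jump to the point $(\xi_{k_1},\Phi(\psi_0),\nu_{k_1})$. The kick $h_{\mathrm{lin}}$ takes this point to $z_{k_1}$.

From here, the orbit passes through the points $z_k$ by Step 4. At each of the landmarks $k_2,\dots,k_{2N+1}$, we must still correct the momentum. At an odd landmark, both the incoming and the prescribed momentum are at most $2e^{-\lambda n/4}$ in size, by Proposition \ref{prop:chain}(b) and (\ref{eq:momentum}). We jump from one to the other. At an even landmark no jump is needed. There (\ref{eq:momentum}) has the same form as at an ordinary site, and we include the correction of the momentum in $h_{\mathrm{lin}}$ from the outset. The orbit thus returns to $z_{k_{2N+1}}$.

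By (\ref{eq:kappa}), each jump of radius $\sigma^2$ has norm at most $Ce^{-\lambda n/8}\sigma^{-2r}\le C\sigma$. The jumps have disjoint supports, so $h_{\mathrm{jump}}$ is generated by one Hamiltonian. For large $n$, the kick $h$ is therefore small, and it has a periodic orbit.

\vspace{3pt}

\emph{Step 6 - The case $E^c=0$.} Take $a=0$ and $t=0$ in Step 2. Then $u\in E^c$ vanishes. The two jumps at $k_\pm$ close up the base orbit, and we choose them independent of $\psi$. By (\ref{eq:sweep}), the angle also closes up after we replace $\beta$ with $\beta+\theta\tau$ for some $\theta\in[0,1]$. This does not affect the base orbit, since $\nu=0$ throughout.

In both cases we have contradicted Assumption \ref{ass}. This proves Theorem \ref{thm:main}. \qed

\section{Closing Lemmas For Forced Flows And Reeb Flows}\label{sec:apps}

In this section, we deduce the remaining results of the introduction.

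\begin{proof}[Proof of Theorem \ref{thm:forcing}]
We may assume that $M$ is connected. If $dH$ vanishes somewhere on $U$, take $k=0$. Otherwise, Sard's theorem gives a regular value $e$ of $H$ whose level meets $U$. Consider
\[X=M\times T^*(\R/\Z)\qquad\text{with}\qquad\widehat H(p,t,E)=H(p)+E-e.\]
Translation in $t$ preserves $\widehat H$ and is generated by $J=E$. The set $\Sigma=H^{-1}(e)\times\R/\Z\times\{0\}$ is a compact regular level of $(\widehat H,J)$.

Apply Theorem \ref{thm:main} to the open set $U\times T^*(\R/\Z)$. By the implicit function theorem, the perturbed zero level is a graph
\[E=e-H(p)-k(t,p),\]
where $k$ is $C^\infty$-small and supported in a fixed compact subset of $\R/\Z\times U$. The closed characteristics of this graph are the orbits of $H+k$ with integer period. So one such orbit lies in $U$ at some time. After translating $k$ in $t$, this time is $0$.
\end{proof}

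\begin{proof}[Proof of Corollary \ref{cor:autonomous}]
Apply Theorem \ref{thm:forcing} to a small ball about $p$. Then conjugate by a Hamiltonian diffeomorphism that moves the periodic point to $p$. As the ball shrinks, this diffeomorphism can be taken $C^\infty$-close to the identity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:reeb}]
Let $Z$ generate the action and let $g=\alpha(Z)$, so that $\iota_Zd\alpha=-dg$. Suppose first that $dg$ vanishes identically on $U$. Then $Z$ is parallel to the Reeb vector-field on $S^1\cdot U$. Since the action is non-trivial and $Y$ is connected, $Z$ does not vanish identically on $U$. So some orbit of the action is already a closed Reeb orbit through $U$.

Otherwise, some regular level $g^{-1}(c)$ meets $U$. Consider the symplectization
\[X=(0,\infty)_\rho\times Y\qquad\text{with}\qquad\omega=d(\rho\alpha),\qquad H=\rho-1,\qquad J=\rho g-c.\]
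The set $\Sigma=\{1\}\times g^{-1}(c)$ is a compact regular level of $(H,J)$. Apply Theorem \ref{thm:main} to $(0,\infty)\times U$. The perturbed zero level is a graph $\rho=1+f$, where $f$ is $C^\infty$-small and supported in $S^1\cdot U$. Its closed characteristics project to the closed Reeb orbits of $(1+f)\alpha$.
\end{proof}

\end{document}
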